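\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\D{{\mathbb D}}
\def\SS{{\mathbb S}}
\def\CO{{\mathcal O}}
\def\CN{{\mathcal N}}
\def\CP{{\mathcal P}}
\def\CC{{\mathcal C}}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\title[Resonances at a critical energy]{Resonances at a critical energy without assumptions on the trapped set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a semiclassical Schr\"odinger operator near a positive critical value $E_0$ of its potential, and ask whether there are resonances at distance $\CO(h)$ from $E_0$ when nothing is known about the other trapped trajectories. We first bound the resolvent for complex values of $h$, and deduce that the spectral projections attached to the critical points do not vanish. A subharmonicity argument carries this information to real $h$. If the critical points of the level are non-degenerate, the disc $D(E_0,Rh)$ contains a resonance outside a set of $h$ of density $\CO(1/R)$. Moreover, the resonance gap cannot exceed half the sum of the positive Lyapunov exponents of any of these points. Finally, at the maximum of an arbitrary bounded potential, we bound the number of resonances from below in terms of the eigenvalues of the inverted potential.
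\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the existence of resonances near the real axis for $P=-h^2\Delta+V$ at the energy of a classical equilibrium. We show that the equilibrium forces resonances at distance $\CO(h)$, for most values of $h$, whatever the rest of the dynamics may be.

The question of whether trapping produces resonances near the real axis goes back to Lax and Phillips \cite{LP}. They conjectured that the resonances of a trapping obstacle come arbitrarily close to the axis. Ikawa \cite{Ik83} disproved this, and conjectured instead that some strip contains infinitely many of them \cite{Ik90}. For several convex bodies with analytic boundary and no eclipse, the modified conjecture is a theorem of Chaubet and Petkov \cite{CP} (see Petkov \cite{Pe} for the smooth case). The semiclassical form of the problem is the following.
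\begin{quote}
If $E_0>0$ is a trapped energy, are there, for a sequence $h\to0$, resonances with $\re z\to E_0$ and $\im z\geq-Ch$?
\end{quote}
At a non-trapping energy there are none, by Martinez \cite{Ma}. At a trapped energy, the resolvent is known to be large (Bony, Burq and Ramond \cite{BBR}, Dyatlov and Waters \cite{DW}), but this does not imply that it has poles.

The simplest trapped trajectories are the equilibria, and every smooth decaying potential which is positive somewhere has one at a positive energy. A strict local minimum carries quasimodes, hence resonances, by Tang and Zworski \cite{TZ}. For unstable equilibria, the available results require a description of the whole trapped set. When it is a single point, the resonances were found by Briet, Combes and Duclos \cite{BCD} and Sj\"ostrand \cite{Sj87} for analytic potentials, and by Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ19} for smooth ones. They lie near an explicit lattice. When homoclinic or heteroclinic curves are present, a different family appears closer to the real axis (Fujii\'e and Ramond \cite{FR}, and the monograph \cite{BFRZ18}). Without such a description, the known lower bounds rest on trace formulas. Sj\"ostrand \cite{Sj97} obtains $ch^{-n}$ resonances in fixed complex neighborhoods of certain energies, and Bony \cite{Bo} reaches the distance $h|\ln h|$ near suitable closed trajectories. To our knowledge, the question above was open even for the non-degenerate maximum of a function in $C_0^\infty(\R^n)$.

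In Section \ref{s4}, we answer it positively for every level whose critical points are non-degenerate, of any index. The potential need only be $C^2$, and there is no dynamical hypothesis. More precisely, we show that any path from the real axis to a point of the lattice passes near resonances for a positive proportion of the values of $h$. This proportion is bounded below by a harmonic measure.

For a degenerate maximum there is in general no lattice. Physicists compute barrier resonances by continuing analytically the bound states of the inverted potential, following Ferrari and Mashhoon \cite{FM}. In Section \ref{s5}, we prove an inequality of this kind which holds for every bounded, compactly supported potential and has an absolute constant. It answers the question at the maximum of every $C^2$ potential of this class which is positive somewhere.

Our first step resembles the method of Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ11}. They make the operator dissipative away from the fixed point and deduce a resolvent bound on a loop of size $h$ around a lattice point. They then obtain the spectral projection by integrating along this loop the resolvent applied to a test function. Their dissipation comes from an escape function, which exists only when nothing else is trapped. We obtain it by giving $h$ a negative argument, which damps every trajectory of non-zero kinetic energy and spares the equilibria. This is done in Section \ref{s3}. The result there is close to known ones for operators with double characteristics (Hitrik and Pravda-Starov \cite{HP}, Henry \cite{He}), and we give a direct proof under our hypotheses. To return to real $h$, we use that spectra depend subharmonically on a holomorphic parameter, an idea of Vesentini \cite{Ve} (see Aupetit \cite{Au}). Subharmonicity gives lower bounds on Lyapunov exponents in the work of Herman \cite{Her}. It was brought into resonance theory by Christiansen \cite{Ch} and Christiansen and Hislop \cite{CH}, for the counting function of generic potentials (see also Cunningham \cite{Cu}). Here the potential is fixed, and the complex parameter is $h$ itself.

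Our statements concern proportions of values of $h$, and we do not know whether exceptional values really occur. We also say nothing about trapped energies which are not critical, or about degenerate critical levels other than the maximum.

\section{Assumptions and resonances}\label{s2}

Let $n\geq1$ and $E_0>0$. We work with the operator
\[
P(h)=-h^2\Delta+V(x),
\]
with domain $H^2(\R^n)$, under the standing hypothesis
\begin{enumerate}
\item[(H1)] $V\in L^\infty(\R^n;\R)$ has compact support.
\end{enumerate}
Long range potentials are treated in Section \ref{s44}. We add one or the other of the following assumptions.
\begin{enumerate}
\item[(H2)] $V$ is of class $C^2$. It has at least one critical point in $V^{-1}(E_0)$, and all its critical points in $V^{-1}(E_0)$ are non-degenerate.
\item[(H3)] $E_0$ is the essential supremum of $V$.
\end{enumerate}

Under (H2), the level $E_0$ contains finitely many critical points $x_c$. If $\kappa_{c,1},\dots,\kappa_{c,n}$ are the eigenvalues of $V''(x_c)$, we put
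\[
\mu_{c,j}=\begin{cases}\sqrt{2\kappa_{c,j}}&\text{if }\kappa_{c,j}>0,\\-i\sqrt{-2\kappa_{c,j}}&\text{if }\kappa_{c,j}<0,\end{cases}
\qquad
w_{c,\alpha}=\sum_{j=1}^n\Big(\alpha_j+\frac12\Big)\mu_{c,j},\quad\alpha\in\N^n .
\]
The \emph{lattice} $\Sigma$ is the set of the $w_{c,\alpha}$. It is a locally finite subset of $\{\im w\leq0\}$. The multiplicity of $w\in\Sigma$ is the number of pairs $(c,\alpha)$ with $w_{c,\alpha}=w$. We write $w_{c,0}=\nu_c-i\gamma_c$. Then $2\gamma_c$ is the sum of the positive Lyapunov exponents, at $(x_c,0)$, of the Hamiltonian flow of $\xi^2+V(x)$.

Suppose for a moment that $x_c$ is a maximum and that $(x_c,0)$ is the only trapped point of energy $E_0$. Then the resonances in $D(E_0,Rh)$ are located, up to $o(h)$, at the points of $E_0+h\Sigma$. This is proved in \cite{Sj87} for analytic potentials, with multiplicities, and in \cite{BFRZ19} for smooth ones. We use this fact only to discuss optimality.

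We now define resonances in a way which allows $h$ to be complex. Let
\[
\D=D(E_0,E_0/2),\qquad \SS=\{h\in\C\setminus\{0\};\ -5\pi/4<\arg h<\pi/4\}.
\]
In particular, negative values of $h$ have argument $-\pi$. For $(z,h)\in\D\times\SS$, set $\lambda=\sqrt z/h$. Since $|\arg z|<\pi/6$, we have
\[
\arg\lambda=\tfrac12\arg z-\arg h\in\,]-\pi/3,4\pi/3[ .
\]
Fix a real $\rho\in C_0^\infty(\R^n)$ equal to $1$ near $\supp V$, and let $R_0(\lambda)=(-\Delta-\lambda^2)^{-1}$ for $0<\arg\lambda<\pi$. The operator $\rho R_0(\lambda)\rho:L^2\to H^2$ extends holomorphically to $-\pi/2<\arg\lambda<3\pi/2$. As an operator on $L^2$, it is therefore holomorphic with values in the Schatten class of order $n$. The regularized determinant
\[
F(z,h)={\det}_n\big(1+h^{-2}VR_0(\lambda)\rho\big)
\]
is holomorphic in $\D\times\SS$ (see \cite{Si}). For $h>0$, the \emph{resonances} of $P(h)$ in $\D$ are the zeros of $F(\cdot,h)$, counted with their order. They are the poles of the continuation of $\rho(P(h)-z)^{-1}\rho$ from $\im z>0$; see \cite{DZ}.

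We need three standard properties of $F$.

(a) For every $h\in\SS$, the function $F(\cdot,h)$ is not identically zero. Indeed, it is the restriction of a holomorphic function of $\lambda$ which does not vanish at $\lambda=it$ for large $t$.

(b) If $0<\arg\lambda<\pi$, then $F(z,h)=0$ if and only if $z$ is in the spectrum of $P(h)$. In that case $z$ is an isolated eigenvalue, and its algebraic multiplicity is the order of the zero. Indeed, with $T=h^{-2}VR_0(\lambda)$, we have
\[
P(h)-z=h^2\big(1+T(1-\rho)\big)(1+T\rho)(-\Delta-\lambda^2).
\]
The outer factors are invertible, because $(T(1-\rho))^2=0$. By the theory of Gohberg and Sigal \cite{GS} (see also \cite[Appendix C]{DZ}), holomorphic invertible factors do not change multiplicities, and the multiplicity of $1+T\rho$ is the order of the zero of its regularized determinant.

(c) For $h>0$, we have $F(\bar z,-h)=\overline{F(z,h)}$. Indeed, the kernels of $R_0(-\bar\lambda)$ and $R_0(\lambda)$ are complex conjugate.

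It is convenient to rescale the zeros. We denote by
\[
Z(h)=\{(z-E_0)/h;\ z\in\D,\ F(z,h)=0\}
\]
the family of rescaled zeros, repeated according to their order, and by $\CN(h,U)$ the number of those which lie in $U\subset\C$. For $h>0$ small and $U$ bounded, $\CN(h,U)$ is thus the number of resonances in $E_0+hU$.

\begin{lemma}\label{l:loc}
Assume {\rm(H1)} and let $w\in Z(h)$.

i) If $-\pi/2\leq\arg h\leq0$, then $\im(hw)\leq0$.

ii) If {\rm(H3)} holds and $-\pi<\arg h<0$, then $\im w<0$.
\end{lemma}

\begin{proof}
Let $z=E_0+hw$. If $0<\arg\lambda<\pi$, property (b) gives a normalized eigenfunction $u$, so that
\begin{equation}\label{e:range}
z=h^2\|\nabla u\|^2+(Vu,u),\qquad\|\nabla u\|>0 .
\end{equation}
In case $i)$, suppose that $\im z>0$. Then $0<\arg\lambda<\pi$, and \eqref{e:range} gives $\im z\leq0$, a contradiction.

In case $ii)$, suppose that $\im w\geq0$. Then $z/h=E_0/h+w$ has positive imaginary part, and hence $0<\arg z-\arg h<\pi$. Now $\arg\lambda$ is the mean of this number and $-\arg h$, so \eqref{e:range} applies. It gives
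\[
w=h\|\nabla u\|^2-h^{-1}\big((E_0-V)u,u\big).
\]
The first term has negative imaginary part, and the second has non-positive imaginary part. This is again a contradiction.
\end{proof}

The \emph{lower density} of a measurable set $S\subset\,]0,+\infty[$ is $\liminf_{\eps\to0}\eps^{-1}|S\cap\,]0,\eps[\,|$. If $|S\cap[\eps,2\eps]|\geq(d-o(1))\eps$ as $\eps\to0$, a dyadic decomposition shows that the lower density is at least $d$. A \emph{weight} is a continuous, compactly supported function $\phi:\C\to[0,1]$. We refer to \cite{Ra} for potential theory. In particular, the maximum principle for bounded subharmonic functions allows finitely many exceptional boundary points.

The paper continues as follows. Section \ref{s3} contains the resolvent estimate for complex $h$. In Section \ref{s4}, we deduce the existence of resonances under (H2). Section \ref{s5} treats the case (H3), and does not depend on Section \ref{s3}. The weights used in Section \ref{s4} are constructed in Appendix \ref{sA}.

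\section{Resolvent estimate and spectral projection for complex $h$}\label{s3}

In this section, $h$ tends to $0$ along a non-real ray. We show that the spectrum near $E_0$ is then governed by the lattice, although the trapped set is arbitrary.

\begin{theorem}[Resolvent estimate]\label{t:res}
Assume {\rm(H1)} and {\rm(H2)}. Fix $s\in\C\setminus\{0\}$ with $-\pi/2<\arg s<0$, and let $h=\eps s$ with $\eps>0$.

i) For every compact set $K\subset\C\setminus\Sigma$, there is $C>0$ such that, for all $w\in K$ and $\eps$ small enough,
\[
\big\|(P(h)-E_0-hw)^{-1}\big\|\leq C\eps^{-1}.
\]

ii) Let $w_0\in\Sigma$ have multiplicity $m$, and let $r>0$. Then $\CN(h,D(w_0,r))\geq m$ for $\eps$ small enough.
\end{theorem}

After the change of variables $x=\sqrt\eps\,y$, the operator $P(h)-E_0-hw$ is unitarily equivalent to $\eps(A_\eps-sw)$, where
\[
A_\eps=-s^2\Delta+W_\eps(y),\qquad W_\eps(y)=\eps^{-1}\big(V(\sqrt\eps\,y)-E_0\big).
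\]
The second derivatives of $W_\eps$ are bounded uniformly in $\eps$. With $y_c=x_c/\sqrt\eps$, Taylor's formula gives
\begin{equation}\label{e:taylor}
|W_\eps(y_c+y)|\leq C|y|^2,\qquad W_\eps(y_c+y)\longrightarrow\tfrac12V''(x_c)y\cdot y\quad\text{as }\eps\to0,
\end{equation}
where the convergence is locally uniform.

\subsection{Construction of test functions}

Fix a critical point $x_c$, and choose orthonormal coordinates in which $V''(x_c)$ is diagonal. The model operator is
\[
Q_c=-s^2\Delta+\frac12V''(x_c)y\cdot y=s^2\sum_{j=1}^n\big(-\partial_j^2+\beta_j^2y_j^2\big),\qquad\beta_j=\frac{\mu_{c,j}}{2s}.
\]
Since $1/s$ lies in the open first quadrant, we have $\re\beta_j>0$ for both signs of $\kappa_{c,j}$. Let $H_k$ denote the Hermite polynomials. The Schwartz functions
\[
\psi_{c,\alpha}(y)=\prod_{j=1}^nH_{\alpha_j}\big(\sqrt{\beta_j}\,y_j\big)e^{-\beta_jy_j^2/2}
\]
are linearly independent, and $Q_c\psi_{c,\alpha}=sw_{c,\alpha}\psi_{c,\alpha}$.

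\begin{lemma}\label{l:model}
Let $w\notin\Sigma$. If $v\in L^2(\R^n)$ satisfies $(Q_c-sw)v=0$ in the sense of distributions, then $v=0$.
\end{lemma}

\begin{proof}
The equation holds in $\mathcal S'(\R^n)$, and $Q_c$ is equal to its transpose. Testing against $\psi_{c,\alpha}$, we get $\int v\psi_{c,\alpha}\,dy=0$ for all $\alpha$. So all the moments of $v\psi_{c,0}$ vanish. The Fourier transform of this function is entire, and hence is zero.
\end{proof}

\subsection{Estimate away from the critical points}

\begin{lemma}\label{l:cube}
Let $K\subset\C$ be compact and $\eta>0$. There is $M>0$ with the following property. Let $\eps>0$, $w\in K$, and let $\CC$ be a translate of the open unit cube whose center $y_0$ satisfies $|W_\eps(y_0)|+|\nabla W_\eps(y_0)|\geq M$. Then, for all $v\in H^2(\CC)$,
\[
\|v\|_{L^2(\CC)}^2\leq\eta\Big(\|\nabla v\|^2_{L^2(\CC)}+\|(A_\eps-sw)v\|^2_{L^2(\CC)}\Big).
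\]
\end{lemma}

\begin{proof}
Suppose not, and translate all the cubes to the cube $\CC$ centered at $0$. We obtain points $w_k\in K$ and potentials $W_k$ with uniformly bounded second derivatives, such that
\[
M_k=|W_k(0)|+|\nabla W_k(0)|\longrightarrow+\infty .
\]
We also obtain functions $v_k$ with $\|v_k\|_{L^2(\CC)}=1$, for which $\nabla v_k$ and $f_k=(-s^2\Delta+W_k-sw_k)v_k$ are bounded in $L^2(\CC)$. Along a subsequence, $v_k$ converges in $L^2(\CC)$ to a function $v$ of norm $1$, by Rellich's theorem. Along a further one, $W_k/M_k$ converges uniformly on $\CC$ to a non-zero affine function $\ell$. Divide the equation by $M_k$ and pass to the limit in the sense of distributions. This gives $\ell v=0$. So $v=0$ almost everywhere, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{t:res}}

We first show that
\begin{equation}\label{e:apriori}
\|v\|\leq C\|(A_\eps-sw)v\|\qquad\text{for }v\in H^2(\R^n),\ w\in K\text{ and $\eps$ small}.
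\end{equation}
Otherwise, there are $\eps_k\to0$, $w_k\to w\in K$ and $v_k$ of norm $1$ such that $f_k=(A_{\eps_k}-sw_k)v_k$ tends to $0$. Taking the imaginary part of $(f_k,v_k)$, we find
\[
|\im s^2|\,\|\nabla v_k\|^2\leq|sw_k|+\|f_k\|.
\]
As $\im s^2\neq0$, there is $C_1$ with $\|\nabla v_k\|^2+\|f_k\|^2\leq C_1$. Tile $\R^n$ by unit cubes, and sum the estimate of Lemma \ref{l:cube}, with $\eta=1/(2C_1)$, over the cubes to which it applies. It follows that at least half of the mass of $|v_k|^2$ lies in cubes whose center $y_0=x/\sqrt{\eps_k}$ satisfies
\[
|V(x)-E_0|<M\eps_k,\qquad|\nabla V(x)|<M\sqrt{\eps_k}.
\]
Since $E_0>0$ and $V$ tends to $0$ at infinity, these points $x$ stay in a compact set. They therefore approach the set of the $x_c$ as $k\to\infty$. By non-degeneracy, each of them is at distance $\CO(\sqrt{\eps_k})$ from some $x_c$. Along a subsequence, there are thus an index $c$ and a fixed ball in which the norm of $v_k(y_c+\cdot)$ is bounded below.

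These translates are bounded in $H^1(\R^n)$. So a subsequence converges in $L^2_{\rm loc}$ to a non-zero $v\in L^2(\R^n)$. By \eqref{e:taylor}, we have $(Q_c-sw)v=0$. This contradicts Lemma \ref{l:model}, and proves \eqref{e:apriori}. The adjoint of $A_\eps-sw$ is $J(A_\eps-sw)J$, where $J$ is the complex conjugation. It satisfies the same estimate, and part $i)$ follows.

For part $ii)$, we may assume that $w_0$ is the only point of $\Sigma$ in the closure of $D(w_0,r)$. For $z\in E_0+h\overline{D(w_0,r)}$, the argument of $\lambda$ tends to $-\arg s\in\,]0,\pi/2[$. By (b) and part $i)$, the number $\CN(h,D(w_0,r))$ is then the rank of the spectral projection
\[
\Pi=-\frac s{2i\pi}\oint_{|w-w_0|=r}(A_\eps-sw)^{-1}\,dw .
\]
Take $\psi=\psi_{c,\alpha}(\cdot-y_c)$ with $w_{c,\alpha}=w_0$. By \eqref{e:taylor} and dominated convergence, $g=(A_\eps-sw_0)\psi$ tends to $0$ in $L^2$. On the circle, we have
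\[
(A_\eps-sw)^{-1}\psi=\frac{\psi-(A_\eps-sw)^{-1}g}{s(w_0-w)},
\]
and part $i)$ gives $\Pi\psi=\psi+o(1)$. There are $m$ such test functions. Those attached to different critical points are asymptotically orthogonal, so their Gram matrix tends to an invertible matrix. Hence $\Pi$ has rank at least $m$ for small $\eps$. \qed

\section{Resonances at a non-degenerate critical level}\label{s4}

We now come back to real values of $h$. Let $U\subset\C$ be a bounded open set and let $\im w\leq0$. We denote by $\omega_U(w)$ the probability that a planar Brownian motion started at $w$ reaches the real axis before leaving $U$. It is zero if $w\notin U$. It is positive if the connected component of $w$ in $U$ meets $\R$. For $w\in U$ with $\im w<0$, it is the harmonic measure of $U\cap\R$ in $U\cap\{\im w<0\}$.

\begin{theorem}[Existence of resonances]\label{t:main}
Assume {\rm(H1)} and {\rm(H2)}. Let $U\subset\C$ be a bounded open set. Let $w_1,\dots,w_N$ be points of $\Sigma$, each repeated at most according to its multiplicity. Then, for every $\delta>0$,
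\[
\liminf_{\eps\to0}\ \frac1{\delta\eps}\int_\eps^{(1+\delta)\eps}\min\big(N,\CN(h,U)\big)\,dh\ \geq\ \sum_{j=1}^N\omega_U(w_j).
\]
\end{theorem}

For $N=1$, the integral measures the set of $h$ for which $E_0+hU$ contains a resonance. The following statements correspond to particular choices of $U$. We denote by $\Lambda$ the closed set of all limits of sequences $w_k\in Z(h_k)$ with $h_k\to0^+$.

\begin{corollary}\label{c:main}
Assume {\rm(H1)} and {\rm(H2)}.

i) For every critical point $x_c$ and every $\eta>0$, the set of $h$ for which $P(h)$ has a resonance in
\[
|\re z-E_0-h\nu_c|<\eta h,\qquad-(\gamma_c+\eta)h<\im z\leq0,
\]
has positive lower density.

ii) There are $c,C>0$ such that the following holds for $R$ large. The set of $h$ for which $D(E_0,Rh)$ contains a resonance has lower density at least $1-C/R$. Moreover, the mean number of resonances in this disc, over $h\in[\eps,2\eps]$, is at least $cR^n$ for $\eps$ small.

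iii) Every continuous path joining a point of $\Sigma$ to the real axis meets $\Lambda$.
\end{corollary}

\begin{remark}
When the trapped set is a single barrier top, the results recalled in Section \ref{s2} show that the constant $\gamma_c$ in $i)$ and the power $R^n$ in $ii)$ cannot be improved. Part $i)$ thus says that additional trapping never widens the resonance free strip. Part $iii)$ says that a lattice point can fail to attract resonances only if $\Lambda$ separates it from the real axis. The resonances generated by homoclinic curves in \cite{BFRZ18}, which accumulate along lines above the lattice, form a screen of this type.
\end{remark}

\begin{remark}
Put $g=h^{-2}$. Then $ii)$ gives resonances of $-\Delta+gV$ at frequencies $\lambda=\sqrt{gE_0}+\CO(1)$. They tend to infinity within a fixed strip, as in the conjecture of Ikawa.
\end{remark}

\subsection{A subharmonic function of $h$}

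This subsection uses only (H1). Let $\phi$ be a weight supported in $D(0,L)$, and let $N\geq1$. For $h\in\SS$ with $|h|<E_0/(2L)$, we set
\begin{equation}\label{e:u}
u(h)=\max\sum_{w\in Z'}\phi(w),
\end{equation}
where $Z'$ runs over the subfamilies of $Z(h)$ with at most $N$ elements. Then $0\leq u\leq N$.

\begin{lemma}\label{l:sub}
The function $u$ is continuous. It is subharmonic in any open set $G$ such that, for all $h\in G$, the weight $\phi$ is subharmonic near each point of $Z(h)$.
\end{lemma}

\begin{proof}
Fix $h_1$. By (a), we can choose $L'\leq L$ such that $\supp\phi\subset D(0,L')$ and $Z(h_1)$ does not meet the circle $|w|=L'$. For $h$ near $h_1$, the argument principle shows that the points of $Z(h)$ in $D(0,L')$ are the roots of a monic polynomial with coefficients holomorphic in $h$. By Puiseux's theorem, there is an integer $q\geq1$ such that, for $h=h_1+t^q$, these roots are holomorphic functions $\zeta_1(t),\dots,\zeta_d(t)$ near $t=0$. So
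\[
u(h_1+t^q)=\max_{\#I\leq N}\ \sum_{j\in I}\phi(\zeta_j(t)).
\]
The right hand side is continuous, and hence $u$ is continuous at $h_1$. If $h_1\in G$, it is a maximum of finitely many functions which are subharmonic near $t=0$. Its mean on $|t|=r$ is therefore at least $u(h_1)$ for small $r$. This mean is also the mean of $u$ on $|h-h_1|=r^q$.
\end{proof}

\subsection{Integration with respect to $h$}

We prove Theorem \ref{t:main}. Let $\phi$ be a weight with $\supp\phi\subset U\subset D(0,L)$, which is subharmonic in $\{\im w<\eta\}$ for some $\eta>0$. Choose $0<\theta_0<\eta/L$ and put
\[
I=[1,1+\delta],\qquad G=\{s\in\C;\ 1<\re s<1+\delta,\ -\theta_0<\im s<0\}.
\]
Let $s\in G$ and $w\in Z(\eps s)\cap\supp\phi$. By Lemma \ref{l:loc} $i)$, we have $\im(sw)\leq0$, and hence $\im w\leq\theta_0L<\eta$. Outside its support, $\phi$ is of course subharmonic. So Lemma \ref{l:sub} shows that, for small $\eps$, the function $u_\eps(s)=u(\eps s)$ is continuous on $\overline G$ and subharmonic in $G$.

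Denote by $\CP f$ the Poisson integral of $f\in L^\infty(\R)$ in the lower half-plane. We claim that
\begin{equation}\label{e:major}
u_\eps(s)\leq\CP(\mathbf 1_Iu_\eps)(s)+2N\,\CP(\mathbf 1_{\R\setminus I})(s)+\frac N{\theta_0}|\im s|\qquad\text{in }G .
\end{equation}
The three terms on the right are bounded, non-negative and harmonic in $G$. The first tends to $u_\eps$ on the interior of $I$. The second is at least $N$ on the vertical sides of $G$, and the third equals $N$ on the bottom side. The maximum principle gives \eqref{e:major}.

Integrate \eqref{e:major} along the segment $I-i\theta$, with $0<\theta<\theta_0$. The Poisson kernel has mass $1$, so
\begin{equation}\label{e:int}
\int_Iu_\eps(t-i\theta)\,dt\leq\int_Iu_\eps(t)\,dt+r(\theta),
\end{equation}
where $r(\theta)$ does not depend on $\eps$. By dominated convergence, $r(\theta)\to0$ as $\theta\to0$. On the other hand, Theorem \ref{t:res} $ii)$ and the continuity of $\phi$ give, for each fixed $s=t-i\theta$,
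\[
\liminf_{\eps\to0}u_\eps(s)\geq\sum_{j=1}^N\phi(w_j).
\]
Apply Fatou's lemma in \eqref{e:int}, and then let $\theta\to0$. We obtain
\[
\liminf_{\eps\to0}\int_Iu_\eps(t)\,dt\geq\delta\sum_{j=1}^N\phi(w_j).
\]
Finally, $u_\eps(t)\leq\min(N,\CN(\eps t,U))$ for $t\in I$. By Lemma \ref{l:weight}, we can choose $\phi$ so that each $\phi(w_j)$ is at least $\omega_U(w_j)$, up to an arbitrarily small error. The theorem follows. \qed

\subsection{Proof of Corollary \ref{c:main}}

For $i)$, we apply the theorem with $N=1$, $\delta=1$, $w_1=w_{c,0}$ and the rectangle
\[
U=\{|\re w-\nu_c|<\eta,\ -\gamma_c-\eta<\im w<\eta\}.
\]

For $ii)$, take $U=D(0,R)$. In the lower half-disc, $1-\omega_U$ is harmonic, takes its values in $[0,1]$ and vanishes on the diameter. By odd reflection and the interior gradient estimate, $1-\omega_U(w)\leq C_0|w|/R$ for $|w|\leq R/2$, where $C_0\geq1$ is an absolute constant. With $N=1$ and a fixed $w_1\in\Sigma$, this gives the first assertion. It also shows that $\omega_U\geq1/2$ at the points of $\Sigma$ in $D(0,R/(2C_0))$. For large $R$, there are at least $c'R^n$ of these, counted with multiplicity. This gives the second assertion.

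For $iii)$, suppose that the path avoids $\Lambda$. It then has a bounded, connected, open neighborhood $U$ whose closure does not meet $\Lambda$. Thus $\CN(h,U)=0$ for all small $h>0$, whereas $\omega_U$ is positive at the initial point of the path. This contradicts the theorem. \qed

\subsection{Long range potentials}\label{s44}

The next result covers the potentials of \cite{Sj87} and \cite{BFRZ11}, without the hypothesis made there on the trapped set.

\begin{proposition}
Theorem \ref{t:main} and Corollary \ref{c:main} remain true if {\rm(H1)} is replaced by the following assumption. The potential $V$ is real on $\R^n$, extends holomorphically to a sector $\{|\im x|<a\langle\re x\rangle\}$ with $a>0$, and tends to $0$ at infinity in this sector.
\end{proposition}

\begin{proof}
Fix $0<\vartheta_0<\pi/8$ with $\tan(2\vartheta_0)<a$. For $|\im\vartheta|<2\vartheta_0$, the operators
\[
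P_\vartheta(h)=-h^2e^{-2\vartheta}\Delta+V(e^\vartheta x),
\]
with domain $H^2(\R^n)$, depend holomorphically on $\vartheta$ and on $h\neq0$. Their spectrum is discrete outside the ray $h^2e^{-2\vartheta}[0,+\infty[$. Consider a disc which does not meet this ray and whose boundary carries no eigenvalue. The eigenvalues in the disc are, locally in $(\vartheta,h)$, the roots of a monic polynomial with holomorphic coefficients \cite[Chapter VII]{Ka}. Real translations of $\vartheta$ give unitarily equivalent operators, so this polynomial does not depend on $\vartheta$. This is the usual argument of complex scaling, and it does not require $h$ to be real.

Let now $\D$ be a disc centered at $E_0$ and contained in $\{|\arg z|<\vartheta_0\}$. For $-\pi/2\leq\arg h<\vartheta_0/2$, we define $Z(h)$ from the eigenvalues of $P_{i\vartheta_0}(h)$ in $\D$. For $h>0$, these are the resonances. The polynomial property above is all that the proof of Lemma \ref{l:sub} uses. Suppose next that $z\in\D$ and $\arg z>2\arg h$. The ray of $P_{it}(h)$ then avoids $z$ for $0\leq t\leq\vartheta_0$, and so $z$ has the same multiplicity for $P_{i\vartheta_0}(h)$ as for $P(h)$. This replaces (b) in the proofs of Lemma \ref{l:loc} $i)$ and Theorem \ref{t:res} $ii)$. Apart from (H2), the rest of Section \ref{s3} uses only that $V$ tends to $0$ at infinity and that $V''$ is bounded. The last point follows from Cauchy's inequalities.
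\end{proof}

\section{Resonances at the maximum of an arbitrary potential}\label{s5}

In this section, we assume (H3) and no regularity at all. For $\eps>0$, consider the self-adjoint operator associated with the inverted potential,
\[
P^\sharp(\eps)=-\eps^2\Delta+E_0-V .
\]
It is non-negative, and its spectrum below $E_0$ consists of eigenvalues $e_1(\eps)\leq e_2(\eps)\leq\cdots$.

\begin{theorem}[Comparison with the inverted potential]\label{t:max}
Assume {\rm(H1)} and {\rm(H3)}. Let $\eps,r>0$ and $R\geq1$, with $Rr<E_0/6$. Suppose that $P^\sharp(\eps)$ has at least $N\geq1$ eigenvalues in $[0,r]$. Then $P(h)$ has more than $N/2$ resonances in $D(E_0,Rr)$ for all $h\in[\eps,2\eps]$ outside a set of measure at most $144\,\eps/R$.
\end{theorem}

This statement is not asymptotic, and its constants depend neither on $V$ nor on the dimension.

\begin{corollary}\label{c:max}
Assume {\rm(H1)} and {\rm(H3)}.

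i) Suppose that $V(x)\geq E_0-C|x-x_0|^m$ near some point $x_0$, with $m>0$. There is $C'>0$ such that, for all $R\geq1$, the set of $h$ for which $D(E_0,Rh^{2m/(m+2)})$ contains a resonance has lower density at least $1-C'/R$.

ii) Suppose that, in orthonormal coordinates centered at some point,
\[
V(x)\geq E_0-\sum_{j=1}^n\frac{\lambda_j^2}4x_j^2+o(|x|^2),
\]
with $\lambda_j\geq0$, and let $\gamma=\frac12\sum_j\lambda_j$. For every $\eta>0$, the set of $h$ for which $P(h)$ has a resonance in
\[
|\re z-E_0|<\eta h,\qquad-(\gamma+\eta)h<\im z\leq0,
\]
has positive lower density.
\end{corollary}

\begin{remark}
Both parts apply, with $m=2$, to every compactly supported $C^2$ potential which is positive somewhere. If the Hessian vanishes at one of the points where $V$ is maximal, then $\gamma=0$. In that case there is a sequence of resonances with $\im z=o(h)$, which is the behavior originally predicted by Lax and Phillips.
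\end{remark}

\begin{remark}
For fixed $r$, Weyl's law for $P^\sharp(\eps)$ allows us to take $N\geq c\,\eps^{-n}$. The theorem then gives $c'h^{-n}$ resonances in any given neighborhood of $E_0$, outside a set of $h$ of arbitrarily small density. For smooth potentials, such a bound holds for all small $h$ by \cite{Sj97}. Here $V$ is only bounded.
\end{remark}

\subsection{Rotation of $h$ to the imaginary axis}

For $K>1$ and $0<t<K$, let
\[
p_K(t)=\frac2\pi\Big(\frac1{1+t^2}-\frac{K^2}{K^4+t^2}\Big).
\]
In the half-disc $\{|s|<K,\ \im s<0\}$, the harmonic measure seen from $-i$ has density $\frac12p_K(|t|)$ on the diameter. We have
\begin{equation}\label{e:pK}
0<p_K\leq1,\qquad\int_0^Kp_K(t)\,dt=1-\frac4\pi\arctan\frac1K .
\end{equation}

\begin{proposition}\label{p:comp}
Let $\phi$ be a weight supported in $D(0,L)$, subharmonic in $\{\im w<0\}$, and such that $\phi(-\bar w)=\phi(w)$. Assume that $K\eps L<E_0/2$ and $e_N(\eps)<E_0/2$. Then the function $u$ defined in \eqref{e:u} satisfies
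\[
\int_0^K\big(N-u(\eps t)\big)p_K(t)\,dt\leq\sum_{k=1}^N\Big(1-\phi\big(-ie_k(\eps)/\eps\big)\Big).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:loc} $ii)$ and Lemma \ref{l:sub}, the function $v(s)=N-u(\eps s)$ is superharmonic in the half-disc. It takes its values in $[0,N]$, and is continuous up to the boundary except possibly at $0$. So $v(-i)$ is at least the integral of $v$ against the harmonic measure. We discard the contribution of the circular arc, which is non-negative. Property (c) gives $Z(-h)=-\overline{Z(h)}$ for $h>0$, so $v$ is even on the diameter. Therefore
\[
\int_0^Kv(t)p_K(t)\,dt\leq v(-i).
\]
Now $P(-i\eps)=E_0-P^\sharp(\eps)$, and $0<\arg\lambda<\pi$ for $h=-i\eps$ and $z\in\D$. By (b), the family $Z(-i\eps)$ contains the numbers $-ie_k(\eps)/\eps$ for $k\leq N$. This gives the stated bound on $v(-i)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:max}}

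Let $b=Rr/(4\eps)$ and
\[
\phi(w)=\min\Big(1,\ \log_2^+\frac{2b}{|w-ib|}\Big).
\]
In the closed lower half-plane we have $|w-ib|\geq b$, so the minimum plays no role there. Thus $\phi$ is subharmonic in $\{\im w<0\}$. It is supported in $\{|w|\leq3b\}$, and $4\eps\cdot3b=3Rr<E_0/2$. So Proposition \ref{p:comp} applies with $K=4$. For $k\leq N$,
\[
1-\phi\big(-ie_k(\eps)/\eps\big)\leq\log_2\Big(1+\frac r{\eps b}\Big)\leq\frac4{R\ln2}\leq\frac6R .
\]

If $\im w\leq0$ and $\phi(w)>0$, then $|w|<\sqrt3\,b$. For $h\in[\eps,2\eps]$, it follows that only the resonances in $D(E_0,Rr)$ contribute to $u(h)$. Let $S$ be the set of $h\in[\eps,2\eps]$ for which there are at most $N/2$ of them. Then $N-u\geq N/2$ on $S$. Moreover $p_4\geq\frac2\pi(\frac15-\frac1{16})\geq\frac1{12}$ on $[1,2]$. The proposition gives
\[
\frac{|S|}\eps\cdot\frac N2\cdot\frac1{12}\leq\frac{6N}R,
\]
which is the required estimate. \qed

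\subsection{Proof of Corollary \ref{c:max}}

For $i)$, take a trial function $\psi((x-x_0)/\ell)$, with $\psi\in C_0^\infty(\R^n)$ and $\ell=\eps^{2/(m+2)}$. The min-max principle gives $e_1(\eps)\leq r:=C_1\eps^{2m/(m+2)}$ for small $\eps$. If $R\geq C_1$, we apply Theorem \ref{t:max} with $N=1$ and with $R/C_1$ in place of $R$. This proves the claim with $C'=144C_1$. For $R<C_1$, the claim is empty.

For $ii)$, the trial functions $\psi(x/\sqrt\eps)$ give
\[
\limsup_{\eps\to0}\frac{e_1(\eps)}\eps\leq\inf_{\psi\in C_0^\infty,\ \|\psi\|=1}\int\Big(|\nabla\psi|^2+\sum_{j=1}^n\frac{\lambda_j^2}4y_j^2|\psi|^2\Big)dy=\gamma .
\]
Let $k=\pi/\eta$. For $\im w\leq0$ and $|\re w|<\eta/2$, define
\[
\phi(w)=\max\big(0,\ e^{k\im w}\cos(k\re w)-e^{-k(\gamma+\eta)}\big).
\]
We put $\phi=0$ in the rest of the closed lower half-plane, and extend it by $\phi(\bar w)=\phi(w)$. This is a weight to which Proposition \ref{p:comp} applies for small $\eps$. It is bounded below by some $c_0>0$ on the segment $-i[0,\gamma+\eta/2]$. Fix $K>1$ with $\frac4\pi\arctan\frac1K\leq c_0/2$. With $N=1$, the proposition and \eqref{e:pK} give, for small $\eps$,
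\[
\int_0^Ku(\eps t)\,dt\geq\int_0^Ku(\eps t)p_K(t)\,dt\geq\frac{c_0}2 .
\]
Since $u\leq1$, the set of $h>0$ where $u(h)>0$ has lower density at least $c_0/(2K)$. For each such $h$, there is a resonance in the stated rectangle. \qed

\appendix

\section{Construction of subharmonic weights}\label{sA}

Here we approximate the function $\omega_U$ by weights which remain subharmonic slightly above the real axis. They are used in the proof of Theorem \ref{t:main}.

\begin{lemma}\label{l:weight}
Let $U\subset\C$ be a bounded open set. There are weights $\phi_k$, supported in $U$ and subharmonic in $\{\im w<1/k\}$, such that
\[
\liminf_{k\to\infty}\phi_k(w)\geq\omega_U(w)\qquad\text{whenever }\im w\leq0 .
\]
\end{lemma}

\begin{proof}
Let $U_k$ be the interior of the union of the closed dyadic squares of side $2^{-k}$ contained in $U$. Put
\[
\chi_k(w)=\min\big(1,\,k\operatorname{dist}(w,\C\setminus U_k)\big).
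\]
On any given compact subset of $U$, we have $\chi_k=1$ for large $k$. The open set $\Omega_k=U_k\cap\{\im w<1/k\}$ is polygonal, hence regular for the Dirichlet problem. Let $\phi_k$ be the continuous function which is harmonic in $\Omega_k$ and equal to $\chi_k$ elsewhere. It is a weight supported in $\overline{U_k}\subset U$. In $\{\im w<1/k\}$, it is non-negative, harmonic in $\Omega_k$ and zero outside $\Omega_k$. So it is subharmonic there.

Let $B$ be a Brownian motion started at $w$, and let $\sigma_k$ be its exit time from $\Omega_k$. Then $\phi_k(w)=\mathbb E\,\chi_k(B_{\sigma_k})$. Suppose that $B$ reaches $\R$ before leaving $U$. Almost surely, it then enters the upper half-plane immediately. So there is a time $T$ with $B([0,T])\subset U$ and $\im B_T>0$. For large $k$, we have $\chi_k=1$ on $B([0,T])$ and $\im B_T>1/k$. Hence $\sigma_k<T$ and $\chi_k(B_{\sigma_k})=1$. Fatou's lemma ends the proof.
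\end{proof}

\end{document}
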